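\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Tt}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Definable flat and complex manifolds]{Topology of definable flat and complex manifolds in o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an o-minimal expansion of a real closed field in which every closed orientable $3$-manifold carries three commuting, everywhere independent definable vector fields, and also definable metrics of constant curvature $-1$, $0$ and $1$. In the same structure every closed manifold of dimension at least $3$ has a definable metric of positive scalar curvature. The method also gives a definably compact complex surface, in the sense of Peterzil and Starchenko, which is not definably homeomorphic to any classical one.
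\end{abstract}

\maketitle

\section{Introduction}

Fix an o-minimal structure $\cM$ on a real closed field $M\supseteq\R$, and put $K=M(\sqrt{-1})$. By a \emph{closed manifold} we mean a compact connected smooth real manifold $X$ without boundary. We realize $X$ as a Nash submanifold of some $\R^d$ and write $X(M)$ for its set of points over $M$.

Baro and Berarducci \cite{BaBe} showed that a definably compact, definably connected abelian definable group of dimension $n\neq4$ is definably homeomorphic to the torus $\Tt^n(M)$. Over the reals only the Lie algebra is needed for this conclusion: a closed $n$-manifold with $n$ commuting, everywhere independent vector fields is a torus. In $\cM$ vector fields cannot be integrated, and the proof in \cite{BaBe} passes to the reals through a triangulation. Homology, homotopy and PL topology can all be transferred in this way \cite{BeOt,BaOt,Sh}. One would like to know whether the restrictions that \emph{geometry} places on topology transfer as well. We consider three instances.

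\begin{enumerate}
\item If $X(M)$ has $\dim X$ commuting, everywhere independent definable vector fields, must $X$ be a torus?
\item If $X(M)$ has a definable metric of constant curvature $\kappa$, or of positive scalar curvature, must $X$ have such a metric?
\item Is every definably compact $K$-manifold definably homeomorphic to $S(M)$ for some compact complex manifold $S$?
\end{enumerate}

Here a $K$-manifold is a definable manifold with a finite atlas of definable charts into $K^n$ and $K$-differentiable transition maps \cite{PeSt}.

For semialgebraic data the three answers are positive, by Tarski's principle. Van den Dries asked whether every sentence true in some o-minimal expansion of a real closed field can be satisfied over $\R$. Hrushovski and Peterzil \cite{HrPe} gave a counterexample using the structure of Lipshitz and Robinson, and further ones appear in \cite{ClLiRo}. These examples rest on functional equations whose formal solutions diverge, and they do not bear on the topology of manifolds.

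We show that all three questions have a negative answer. In dimension $3$ the hypothesis of (1), and that of constant curvature in (2), turn out to say nothing at all about an orientable $X$. More precisely, there is one o-minimal structure in which:
\begin{itemize}
\item \emph{every} closed orientable $3$-manifold has three commuting, everywhere independent definable vector fields (Theorem \ref{abelian});
\item \emph{every} closed orientable $3$-manifold has definable hyperbolic, flat and spherical metrics, and \emph{every} closed manifold of dimension $\geq3$ has a definable metric of positive scalar curvature (Theorem \ref{riemannian}).
\end{itemize}
So the theorems of Bieberbach, Bonnet--Myers and Cartan--Hadamard fail in this structure, and so do the obstructions to positive scalar curvature on tori and on K3 surfaces. As for (3), every local smoothing of an isolated singularity of a compact complex space is realized by a $K$-manifold in a suitable structure (Theorem \ref{complex}). This gives a counterexample in real dimension $4$ (Corollary \ref{surface}).

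All of this comes from one construction (Theorem \ref{gluing}). An infinitesimal discontinuity, placed at a gap of the field, can be hidden by a generic analytic function, in the sense that a field automorphism moves it to a different gap. The resulting object is definable in two weakly o-minimal structures with no definable gap in common, and so it is definable in an o-minimal one. Generic functions were used to build o-minimal structures over $\R$ by Le Gal \cite{LG}. The derivations in Section 2 are those of \cite{Wi,FoKa}. The passage between surgeries and Dehn twists in Section 3 is due to Lickorish \cite{Li}.

Besides basic o-minimality \cite{vdD} and the results of \cite{DMM,DrLe} recalled in Section 2, we rely on the following facts.

\begin{fact}\label{three}
Let $X$ be a closed orientable $3$-manifold.
\begin{enumerate}
\item[(a)] \emph{\cite{Ka}} $X$ is obtained by surgery on a link in $S^3$ whose framings are all even integers.
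\item[(b)] \emph{\cite{HLM85}} $X$ is a finite cover of $S^3$ branched along the figure-eight knot.
\item[(c)] \emph{(Thurston; see \cite{HLM95})} $S^3$ has cone metrics of curvature $-1$, $0$ and $1$ whose singular locus is the figure-eight knot, with cone angles $\pi/2$, $2\pi/3$ and $\pi$ respectively.
\end{enumerate}
\end{fact}

\begin{fact}\label{psc}
Let $W$ be a compact connected manifold of dimension $\geq3$ with nonempty boundary.
\begin{enumerate}
\item[(a)] \emph{\cite[Theorem 1.1]{SWW}} Every metric on $\partial W$ extends to a metric of positive scalar curvature on $W$.
\item[(b)] \emph{\cite[Theorem 5]{BMN}} Let $g$ on $W$ and $\tilde g$ near $\partial W$ have positive scalar curvature. Suppose that they agree along $\partial W$, and that the mean curvatures for the outward normal satisfy $H_g>H_{\tilde g}$. Then $W$ has a metric of positive scalar curvature equal to $\tilde g$ near $\partial W$.
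\end{enumerate}
\end{fact}

\begin{fact}\label{gompf}
\emph{(\cite{Go}, \cite[\S7]{FiSt}; see also \cite[\S3]{LePa})} The smooth $4$-manifold obtained from the elliptic surface $E(4)$ by rationally blowing down one section admits no complex structure.
\end{fact}

\begin{fact}\label{haupt}
\emph{(O-minimal Hauptvermutung \cite{Sh})} Finite simplicial complexes whose realizations over $M$ are definably homeomorphic have isomorphic subdivisions.
\end{fact}

\section{Construction of the structure}

We use \emph{subanalytic} to mean definable in $\R_{an}$. A \emph{base} is an expansion $\cR$ of the real field by countably many restricted analytic functions. Any countable collection of subanalytic objects is definable in some base.

From now on $M$ is the following field. Let $\Gamma$ be the ordered $\Q$-vector space with a basis $(e_\xi)_{\xi<\omega_1}$ such that $0<e_\xi\ll e_{\xi'}$ for $\xi<\xi'$. Consider the Hahn fields
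\[
k=\R((\Gamma)),\qquad M=k((t^{\Q}))=\R((\Q\times\Gamma)).
\]
By \cite{DMM} they are naturally models of the theory of $\R_{an}$, with $\R\prec k\prec M$. We write $(M,\cR)$ for the reduct of $M$ to the language of a base $\cR$, and we put $k^c=k(\sqrt{-1})$.

Let $\cO_1$ and $\cO_2$ be the convex hulls in $M$ of $\R$ and $k$, with maximal ideals $\mm_1\supset\mm_2$. The \emph{monad} of $x\in k^d$ is the set of points $x+\xi$ with all coordinates of $\xi$ in $\mm_2$. Every formal power series over $k$ converges $t$-adically at such a $\xi$. By Taylor's formula, restricted analytic functions are given by their Taylor series for increments in $\mm_2$.

Fix $n\geq1$ and let $\Delta=[-1,1]^{2n}\subset\C^n$. An entire function $A\colon\C^n\to\C$ induces a function $\Delta(M)\to K$, also denoted by $A$.

\begin{definition}
A function $A^*\colon\Delta(M)\to K$ is a \emph{perturbation} of $A$ if for every $x\in\Delta(k)$ there is a series $P_x\in k^c[[\xi_1,\dots,\xi_n,\tau]]$ such that $P_x(\xi,0)$ is the Taylor series of $A$ at $x$, and $A^*(x+\xi)=P_x(\xi,t)$ at all points of $\Delta(M)$ in the monad of $x$.
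\end{definition}

No compatibility is required between the series attached to different points.

\begin{theorem}\label{gluing}
For every base $\cR$ there is an entire function $A$ on $\C^n$ with the following property. For every perturbation $A^*$ of $A$, the sets definable with parameters in both
\[
\cN_1=(M,\cR,A,\cO_1)\qquad\text{and}\qquad\cN_2=(M,\cR,A^*,\cO_2)
\]
are the definable sets of an o-minimal expansion $\cM$ of $(M,\cR)$.
\end{theorem}

The main point is the next lemma.

\begin{lemma}\label{absorb}
For every base $\cR$ there is an entire function $A$ such that, for every perturbation $A^*$, some automorphism $\sigma$ of $(M,\cR,\cO_2)$ satisfies $\sigma\circ A=A^*\circ\sigma$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{gluing}]
Take $A$ as in the lemma. The sets in question include the $(M,\cR)$-definable ones and are closed under all first order operations. So we only have to examine subsets of $M$.

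The structure $(M,\cR,A)$ is o-minimal, being a reduct of a model of the theory of $\R_{an}$. Each $\cO_l$ is the convex hull of an elementary substructure, so it is a proper $T$-convex subring in the sense of \cite{DrLe}. By the lemma $\cN_2\cong(M,\cR,A,\cO_2)$. Thus each $\cN_l$ is an o-minimal structure expanded by a proper $T$-convex subring. By \cite[(3.10)]{DrLe} it eliminates quantifiers once the $\emptyset$-definable functions of its o-minimal part are named.

So an $\cN_l$-definable set $S\subseteq M$ is a Boolean combination of intervals and sets $f^{-1}(\cO_l)$, with $f$ definable in the o-minimal part. By the monotonicity theorem $S$ has finitely many convex components. Moreover, if a component ends at a gap of $M$, then an increasing or decreasing bijection between intervals carries this gap to one of the two ends of $\cO_l$.

Now $\cO_1$ has countable cofinality. The set of elements above it has countable coinitiality, as witnessed by elements of valuation $-e_0/m$ for $m\geq1$. On the other hand $\cO_2$ has cofinality $\omega_1$. Hence no gap arises both for $l=1$ and for $l=2$. A set $S$ definable in both structures is therefore a finite union of points and intervals.
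\end{proof}

\begin{proof}[Proof of Lemma \ref{absorb}]
In this proof ``$\emptyset$-definable'' and ``independent'' refer to $\cR$. For $s\geq1$ and $p\geq0$ consider the map
\[
J_{s,p}A\colon(z_1,\dots,z_s)\longmapsto\big(z_i,\partial^\nu A(z_i)\big)_{i\leq s,\ |\nu|\leq p},
\]
defined on tuples of distinct points of $\C^n$, and regard its target as some $\R^d$. We choose $A$ so that every $J_{s,p}A$ is transverse to every $\emptyset$-definable $C^{2ns+1}$-cell $Z\subseteq\R^d$.

Such an $A$ exists by Baire's theorem in the space of entire functions. Indeed, transversality at those points of a given compact set which are mapped into a given compact subset of $Z$ is an open condition. It is dense by the parametric transversality theorem, because $(z,P)\mapsto J_{s,p}(A+P)(z)$ is a submersion when $P$ ranges over the polynomials of degree at most $s(p+1)$. Since $\cR$ has a countable language, countably many such conditions suffice.

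Let $B$ be a basis of $k$ for the definable closure of $\cR$. Each $a\in k$ has the form $f(b)$, with $f$ $\emptyset$-definable and $b$ a tuple of distinct elements of $B$. Every $\emptyset$-definable set containing $b$ contains a neighbourhood of $b$. So the germ of $f$ at $b$ is determined by $a$, and it is $C^p$ for every $p$. For $v\in k^B$ put
\[
\delta_v(a)=\sum_i\partial_if(b)\,v_{b_i}.
\]
Then $\delta_v$ obeys the chain rule for $\emptyset$-definable $C^1$ functions. We apply it coordinatewise to tuples and to $k^c$. If $a=f(b)$ is an independent $e$-tuple, then $Df$ has constant rank near $b$, and this rank is $e$ by dimension. In that case $v\mapsto\delta_v(a)$ maps onto $k^e$. For $x\in\Delta(k)$ and a multi-index $\nu$ set
\[
\Theta_{x,\nu}(v)=\delta_v\big(\partial^\nu A(x)\big)-\sum_{l=1}^n\partial_l\partial^\nu A(x)\,\delta_v(x_l).
\]

\emph{Claim.} For any family $(c_{x,\nu})$ in $k^c$ there is $v\in k^B$ with $\Theta_{x,\nu}(v)=c_{x,\nu}$ for all $x,\nu$.

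The real and imaginary parts of the $\Theta_{x,\nu}$ are linear forms, each involving finitely many coordinates of $v$. It suffices to show that they are linearly independent. So we may restrict attention to distinct points $x^1,\dots,x^s$ and to $|\nu|\leq p$.

Let $w=J_{s,p}A(x^1,\dots,x^s)$, and let $Z$ be a $\emptyset$-definable $C^{2ns+1}$-cell of least dimension containing $w$. The coordinates of $w$ which parametrize $Z$ are independent. Hence the vectors $\delta_v(w)$ fill the tangent space $T_wZ$. The tuple $(\Theta_{x^i,\nu}(v))$ is the image of $\delta_v(w)$ under a surjective linear map whose kernel is the image of the differential of $J_{s,p}A$. Transversality over $\Delta^s$ is a first order property in $\R_{an}$, so it holds in $k$. It says that this linear map is still surjective on $T_wZ$. The claim follows.

For $u\in(t\,k[[t]])^B$ the map $b\mapsto b+u_b$ is elementary for $\cR$, again because $\emptyset$-definable sets containing a tuple from $B$ contain a neighbourhood of it. It extends to an elementary embedding $j_u\colon(k,\cR)\to(M,\cR)$. Taylor's formula shows that $j_u(a)\in a+t\,k[[t]]$, and that for $m\geq1$ and $v\in k^B$
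\[
j_{u+t^mv}(a)\equiv j_u(a)+t^m\delta_v(a)\pmod{t^{m+1}}.
\]
Let $A^*$ be given by the series $P_x$, and put
\[
E_{x,\nu}(u)=j_u\big(\partial^\nu A(x)\big)-(\partial^\nu_\xi P_x)\big(j_u(x)-x,\,t\big)\in t\,k^c[[t]].
\]
Then $E_{x,\nu}(u+t^mv)\equiv E_{x,\nu}(u)+t^m\Theta_{x,\nu}(v)$ modulo $t^{m+1}$. Applying the claim for $m=1,2,\dots$ in turn, we find $u$ for which all the $E_{x,\nu}(u)$ vanish.

Write $j=j_u$ and define $\sigma(\sum a_qt^q)=\sum j(a_q)t^q$. This is a ring endomorphism of $M$, and $\sigma(y)-y\in ty\,\cO_2$ for all $y$. So $\sigma$ is continuous, preserves the order and $\cO_2$, and has the inverse $\sum_{m\geq0}(1-\sigma)^m$.

Let $f$ be a restricted analytic function of $\cR$, and let $x+\xi$ be a point of its cube lying in the monad of $x$. The derivatives of $f$ are $\emptyset$-definable, so
\[
\sigma\big(f(x+\xi)\big)=\sum_\nu\frac{\partial^\nu f(j(x))}{\nu!}\,\sigma(\xi)^\nu=f\big(\sigma(x+\xi)\big).
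\]
Thus $\sigma$ is an automorphism of $(M,\cR,\cO_2)$. Finally, the equations $E_{x,\nu}(u)=0$ give
\[
\sigma\big(A(x+\xi)\big)=\sum_\nu\frac{j(\partial^\nu A(x))}{\nu!}\,\sigma(\xi)^\nu=P_x\big(j(x)-x+\sigma(\xi),t\big)=A^*\big(\sigma(x+\xi)\big).\qedhere
\]
\end{proof}

In the applications we use two step functions. For $l=1,2$ let $H_l(y)=1$ if $y>\mm_l$, and $H_l(y)=0$ otherwise. The function $H_l$ is definable in $\cN_l$. Both functions are constant on the cosets of $\mm_2$, so they are locally constant.

\section{Abelian case}

In this section and the next $r\geq2$ is an arbitrary integer, and auxiliary maps are taken subanalytic and of class $C^{r+1}$.

\begin{theorem}\label{abelian}
There is an o-minimal structure $\cM$ on $M$ such that, for every closed orientable $3$-manifold $X$ and every $r$, there are three commuting, everywhere independent, definable $C^r$ vector fields on $X(M)$. Each point has a definable chart in which they are the coordinate vector fields.
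\end{theorem}

Call a definable $1$-form \emph{locally exact} if it has a definable primitive near each point. An \emph{abelian coframe} on a $3$-manifold is a triple of everywhere independent, locally exact definable $C^r$ forms. Its local primitives are charts, by the inverse function theorem, so the dual vector fields are as required by the theorem.

Identify $\R^2$ with $\C$ and let $\omega=(x\,dy-y\,dx)/2\pi(x^2+y^2)$. We assume that our bases define the restricted sine and cosine, and hence the branches of the argument.

\begin{lemma}\label{eta}
For every base $\cR$ there is an o-minimal expansion $\cM$ of $(M,\cR)$ in which, for every $r$, some locally exact definable $C^r$ form $\eta$ on $M^2$ agrees with $\omega$ on $\{x^2+y^2\geq1\}$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{gluing} with $n=2$. Let $a$ be the real part of $A$ on the real square $[-1,1]^2\subset\Delta$, and let $q=x^2+y^2-1/4$. Suppose $p$ is a $k$-point of this square with $0<q(p)\in\mm_1$. Let $\phi_p\in k[[\xi_1,\xi_2]]$ be the Taylor series of the primitive of $\omega$ vanishing at $p$, and let $P_p$ be the Taylor series of $A$ at $p$ minus $\tau\phi_p$. On all other monads put $A^*=A$. Let $\cM$ be the resulting structure.

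The real part $a^*$ of $A^*$ on the square satisfies
\[
da^*=da-t\,\big(H_2(q)-H_1(q)\big)\,\omega.
\]
Take a semialgebraic $C^{r+1}$ function $\rho$ on $\R^2$, equal to $1$ near the circle $q=0$ and compactly supported in the open unit disc. Define
\[
\eta=t^{-1}d(\rho a)+H_1(q)\,\omega=t^{-1}d(\rho a^*)+H_2(q)\,\omega,
\]
where the terms $H_l(q)\,\omega$ are zero near the origin. The two expressions show that $\eta$ is definable in $\cN_1$ and in $\cN_2$, hence in $\cM$. It is $C^r$ because $H_1(q)$ is locally constant, and it equals $\omega$ on and outside the unit circle.

On a disc $U$ of radius $t$ the function $H_1(q)$ is constant, so $H_1(q)\,\omega$ has a primitive definable in $(M,\cR)$. The restriction of $\rho a^*-\rho a$ to $U$ is also definable in $(M,\cR)$. Hence $\rho a|_U$ is definable in $\cM$, and $\eta$ has a definable primitive on $U$.
\end{proof}

For each $X$ and $r$, the proofs in this section and the next use finitely many subanalytic objects, none of which depends on $\eta$. Up to Nash diffeomorphism there are only countably many $X$. We fix a base defining all these objects, and we let $\cM$ be given by Lemma \ref{eta}. It is enough to work on any compact subanalytic $C^{r+1}$ manifold diffeomorphic to $X$. Indeed, a diffeomorphism to $X$ can be made subanalytic by polynomial approximation in charts, a partition of unity, and a Nash retraction onto $X$.

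Fix $\chi\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. For a map $w\colon\R/\Z\to\R/\Z$ let $\beta_w$ be the pullback of $\eta$ under
\[
(y,z)\longmapsto1-\chi(z)+\chi(z)\exp\big(2\pi\sqrt{-1}\,w(y)\big).
\]
It is a locally exact combination of $dy$ and $dz$. It equals $dw$ near $z=1$. It vanishes near $z=0$, and also over every open interval on which $w$ vanishes.

Let $Q=[1/4,3/4]^2\subset\Tt^2=\R^2/\Z^2$. Let $\theta_a,\theta_b$ be the right-handed Dehn twists about the two coordinate circles, supported away from $Q$. Let $Y$ be the mapping torus of $(\theta_a\theta_b)^7$. It contains the solid torus $V=Q\times S^1$. A \emph{closed braid} is a link in the interior of $V$ transverse to the horizontal squares $Q\times\{z\}$.

Each component of a closed braid has a meridian $\mu$ and a \emph{flat longitude} $\lambda$, obtained by pushing the component along a constant horizontal vector. We call a surgery \emph{elementary} if its slope is $\mu+e\lambda$ with $e\in\Z$. Since homeomorphic $3$-manifolds are diffeomorphic, Theorem \ref{abelian} follows from the next two lemmas.

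\begin{lemma}
A manifold obtained from $Y$ by elementary surgeries on a closed braid has an abelian coframe in $\cM$.
\end{lemma}

\begin{proof}
A \emph{step} is a degree one map $w\colon\R/\Z\to\R/\Z$ which vanishes outside a short interval. Let $P\subset\Tt^2$ be finite. Call a shear $(x,y)\mapsto(x+u(y),y)$ \emph{admissible for $P$} if $du=\sum c_i\,dw_i$, where the $c_i$ are real and the $w_i$ are steps vanishing near the ordinates of the points of $P$. We use the same term with $x$ and $y$ interchanged. An admissible shear is a translation near each point of $P$.

Suppose that $\varphi_j$ is admissible for $P_{j-1}$ and $P_j=\varphi_j(P_{j-1})$ for $j=1,\dots,m$, and that $P_m=P_0$. Glue $m$ copies of $\Tt^2\times[0,1]$ cyclically, identifying $(p,1)$ in the $j$-th copy with $(\varphi_j(p),0)$ in the next. On the $j$-th copy take the coframe
\[
\Big(dx+\sum c_i\beta_{w_i},\ dy,\ dz\Big),
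\]
or its analogue with $x$ and $y$ interchanged. Its exterior product is $dx\wedge dy\wedge dz$. It equals $(dx,dy,dz)$ near the bottom and $\varphi_j^*(dx,dy,dz)$ near the top. We thus get an abelian coframe on the glued manifold. It equals $(dx,dy,dz)$ near the link formed by the segments $P_{j-1}\times[0,1]$.

Every closed braid in $V\subset Y$ arises in this way, with its flat longitudes. To see this, approximate the corresponding loop of configurations by a polygonal loop with generic vertices, and pass between consecutive vertices by changing one coordinate at a time. In each move one point travels parallel to an axis, say the $x$-axis, and no other point has the same ordinate. The move is effected by an admissible shear with $u$ real valued and $du=c\,(dw_1-dw_2)$. The isotopy $su$, $0\leq s\leq1$, traces out the move and acts by translations near all the points. Finally $\theta_a$ and $\theta_b$ are shears admissible for every $P\subset Q$, and we append the fourteen factors of $(\theta_a\theta_b)^7$.

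A component of the link now has a neighbourhood $D\times\R/\ell\Z$, with $D\subset\C$ a disc, on which the coframe is $(dx,dy,dz)$. The surgery of slope $\mu+e\lambda$ replaces it by another copy with coordinates $(\zeta,z')$, attached by $z=z'+e\ell\arg(\zeta)/2\pi$. Let $\eta_\varepsilon$ be the pullback of $\eta$ under $\zeta\mapsto\zeta/\varepsilon$, for a small real $\varepsilon>0$. Then $(dx,dy,dz'+e\ell\,\eta_\varepsilon)$ is an abelian coframe on the new solid torus. It agrees with the old one where $|\zeta|\geq\varepsilon$.
\end{proof}

\begin{lemma}
Every closed orientable $3$-manifold $X$ is obtained from $Y$ by elementary surgeries on a closed braid.
\end{lemma}

\begin{proof}
\emph{Claim.} On a component of a closed braid, a surgery of slope $\lambda+p\mu$ with $p$ odd can be replaced by elementary surgeries on a closed braid inside a thin tube around the component.

Call a slope available if it can be so replaced. Let $\gamma$ be a curve of slope $\lambda+j\mu$ on a concentric torus in the tube. It is a closed braid. The longitude which the torus induces on it is $\lambda_\gamma+j\mu_\gamma$, because the radial vector turns $j$ times. Surgery on $\gamma$ with slope
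\[
\mu_\gamma+e(\lambda_\gamma+j\mu_\gamma)=(1+ej)\mu_\gamma+e\lambda_\gamma
\]
amounts to cutting along the torus and regluing by the power $\theta_\gamma^e$ of the Dehn twist, for a fixed choice of sign convention. This surgery is elementary if $j=0$, and also if $j=\pm1$ and $e=-2j$.

Using nested tori, we see that the set of available slopes is closed under $\theta_\lambda^{\pm1}$, $\theta_{\lambda+\mu}^{-2}$ and $\theta_{\lambda-\mu}^{2}$. The slopes $\lambda\pm\mu$ are the images of $\mu$ under $\theta_\lambda$ and its inverse. By conjugation the set is therefore closed under $\theta_\mu^{\pm2}$. It contains $\lambda+\mu$, and the claim follows.

Let $c$ be the core of $V$. On the one-holed torus $\Tt^2\setminus\operatorname{int}Q$, the map $(\theta_a\theta_b)^6$ is isotopic relative to the boundary to the boundary twist. Moreover $\theta_a\theta_b$ is the monodromy of the trefoil knot. Hence, for a suitable $\epsilon=\pm1$, the elementary surgery on $c$ of slope $\lambda+\epsilon\mu$ turns $Y$ into $S^3$.

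Let $\gamma$ be a curve of this slope on a torus around $c$. In $S^3$ it bounds a meridian disc of the new solid torus. So it is unknotted, and its Seifert longitude is the one induced by the torus. This differs from its flat longitude by one meridian.

Let $U$ be a thin tube around $\gamma$, fibred by horizontal discs. By Fact \ref{three}(a), $X$ is obtained from $S^3$ by surgery on an evenly framed link. By Alexander's braiding theorem we may take this link to be a closed braid in the unknotted solid torus $U$. It is then a closed braid in $V$, disjoint from $c$.

Consider a component with $s$ strands. Take a product structure on $U$ which induces the Seifert longitude of $\gamma$. In it, the constant push-off of the component links the component a number of times equal to its writhe. The writhe is congruent to $s-1$ modulo $2$, since the strands are permuted cyclically. Passing to the flat product structure turns the push-off once along each strand, which adds $\pm s$. So the flat longitude has odd framing, and each even framing is a slope $\lambda+p\mu$ with $p$ odd. We conclude by the claim.
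\end{proof}

\section{Riemannian case}

We keep the structure $\cM$ of the previous section.

\begin{theorem}\label{riemannian}
Let $X$ be a closed manifold and let $r\geq2$.
\begin{enumerate}
\item[(a)] If $X$ is orientable of dimension $3$, then for each $\kappa\in\{-1,0,1\}$ there is a definable $C^r$ metric of constant sectional curvature $\kappa$ on $X(M)$.
\item[(b)] If $\dim X\geq3$, there is a definable $C^r$ metric of positive scalar curvature on $X(M)$.
\end{enumerate}
\end{theorem}

Let $(f,h)$ be one of the pairs $(\sinh s,\cosh s)$, $(s,1)$, $(\sin s,\cos s)$, $(\sin s,1)$. For $L\in GL_2(\R)$ define a metric on $(0,1]\times\Tt^2$ by
\begin{equation}\label{tube}
g_L=ds^2+f(s)^2\alpha_1^2+h(s)^2\alpha_2^2,\qquad(\alpha_1,\alpha_2)=L(dx,dy).
\end{equation}
For the first three pairs it has constant curvature $-1$, $0$, $1$ respectively. For the last it has scalar curvature $2$. Given $0<s_0\leq1$, we regard $(s,2\pi x)$ as polar coordinates on the disc $D$ of radius $s_0$. Then $g_L$ lives on the complement of the core of $D\times S^1$. For most $L$ it does not extend over the core.

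\begin{lemma}\label{fill}
For every $L$ there is a definable $C^r$ metric on $(D\times S^1)(M)$ which equals $g_L$ near the boundary and has everywhere the curvature just described.
\end{lemma}

\begin{proof}
Let $L_0$ be the diagonal matrix with entries $2\pi$ and $(\det L)/2\pi$. The metric $g_{L_0}$ extends analytically over the core. Write $L=L_0E_1\cdots E_m$ with the $E_j$ elementary unipotent matrices, and put $L_j=L_0E_1\cdots E_j$.

Divide $[s_0/3,2s_0/3]$ into $m$ intervals and rescale the $j$-th one to $0\leq z\leq1$. Suppose that $E_j(dx,dy)=(dx+c\,dy,dy)$, the other case being symmetric. Over the $j$-th interval put
\[
(\alpha_1,\alpha_2)=L_{j-1}(dx+c\,\beta_w,\ dy),\qquad w(y)=y.
\]
This equals $L_{j-1}(dx,dy)$ near $z=0$ and $L_j(dx,dy)$ near $z=1$. Use $L_0(dx,dy)$ for $s\leq s_0/3$ and $L(dx,dy)$ for $s\geq2s_0/3$.

The forms $\alpha_1,\alpha_2$ are locally exact, and $ds\wedge\alpha_1\wedge\alpha_2=(\det L)\,ds\wedge dx\wedge dy$. So the first formula in \eqref{tube} defines a metric. If $u_1,u_2$ are local primitives, then in the chart $(s,u_1,u_2)$ the metric is $ds^2+f^2du_1^2+h^2du_2^2$. It therefore has the required curvature.
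\end{proof}

\begin{proof}[Proof of Theorem \ref{riemannian}]
(a) Take the cone metric of curvature $\kappa$ from Fact \ref{three}(c), and remove an open tube of small radius $s_0$ around the knot. Let $W\subset X$ be the preimage of what remains under the covering of Fact \ref{three}(b). It is a compact analytic Riemannian manifold of curvature $\kappa$, and $X$ is obtained from it by attaching solid tori.

In cylindrical coordinates about the singular geodesic, the metric near each boundary torus of $W$ has the form $g_L$. After a change of coordinates in $GL_2(\Z)$, the $x$-circles are the meridians of the corresponding solid torus of $X$. Lemma \ref{fill} extends the metric over these solid tori.

(b) Let $n=\dim X$. Embed $D^2\times\Tt^{n-2}$ in a ball of $X$, and let $W$ be the complement of its interior. Write $\partial W=\Tt^2\times\Tt^{n-3}$, with the $x$-circles bounding the discs. By Fact \ref{psc}(a), $W$ has a metric $g$ of positive scalar curvature inducing the standard flat metric on $\partial W$.

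On a normal collar of $\partial W$ let $s-s_0$ be the distance from the boundary. There let $\tilde g$ be the product of $g_L$ with the flat metric of $\Tt^{n-3}$, where $(f,h)=(\sin s,1)$ and $L$ is diagonal with entries $1/\sin s_0$ and $1$. Then $\tilde g=g$ along $\partial W$, and $H_{\tilde g}=-\cot s_0$. For small $s_0$, Fact \ref{psc}(b) gives a metric of positive scalar curvature on $W$ which equals $\tilde g$ near $\partial W$.

Attaching $D\times S^1\times\Tt^{n-3}$ gives back $X$. After a small isotopy, the inclusion in $X$ of this tube, enlarged by part of the collar, is analytic. By $C^2$ approximation we make the metric on $W$ subanalytic and $C^r$, keeping it unchanged near $\partial W$ and keeping its scalar curvature positive. On the tube we use the product of the metric of Lemma \ref{fill} with the flat metric of $\Tt^{n-3}$.
\end{proof}

\section{Complex case}

In this section $X_0$ is a compact connected complex space of pure dimension $n$ with a single singular point $o$. A \emph{local smoothing} consists of a germ $(Z,o)\subset(\C^d,0)$ of pure dimension $n+1$, smooth away from $o$, and a holomorphic function $F$ on it. We require that $F$ be a submersion away from $o$ and that $F^{-1}(0)=(X_0,o)$. Replacing a conical neighbourhood of $o$ by the Milnor fibre of $F$ gives a closed manifold $X$, the \emph{topological smoothing}. Classically $X$ need not be complex, since there are obstructions to extending a local deformation to all of $X_0$.

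\begin{theorem}\label{complex}
For every local smoothing there is an o-minimal structure on $M$ in which some definably compact $K$-manifold is definably homeomorphic to $X(M)$.
\end{theorem}

\begin{corollary}\label{surface}
In some o-minimal structure on $M$ there is a definably compact $K$-manifold of $K$-dimension $2$ which is not definably homeomorphic to $S(M)$ for any compact complex surface $S$.
\end{corollary}

\begin{proof}
A section of $E(4)$ is a rational curve of self-intersection $-4$. Contract it to obtain $X_0$. The singularity has the local smoothing $Z=\C^3/\{\pm1\}$, $F=z_1z_2-z_3^2$, and $X$ is the rational blow-down of Fact \ref{gompf}.

Suppose that $X(M)$ and $S(M)$ are definably homeomorphic. Choose smooth triangulations of $X$ and $S$, which we may take semialgebraic by approximation. By Fact \ref{haupt} they are PL-isomorphic. In dimension $4$ this implies that $X$ and $S$ are diffeomorphic \cite{Ce}, contrary to Fact \ref{gompf}.
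\end{proof}

\begin{proof}[Proof of Theorem \ref{complex}]
We join $X_0$ to the fibre $F^{-1}(t)$ along a gap, and then hide the gap by generic changes of coordinates.

\emph{The underlying space.} Let $q=C(|z|^2-\varepsilon_0^2)$ on $Z$, with $\varepsilon_0$ a Milnor radius and $C$ large. Put $\Sigma=X_0\cap\{q=0\}$ and $N=X_0\cap\{|q|<4\}$. The nearest point projection to $\Sigma$, together with $q$ and $F$, identifies a neighbourhood of $\Sigma$ in $Z$ real analytically with $N\times\{|\tau|<\tau_0\}$. Under this identification $F$ becomes $\tau$.

For small real $\tau>0$, glue $X_0\setminus\{q\leq-4\}$ to $F^{-1}(\tau)\cap\{q<4\}$ along $N$. We regard $q$ as equal to $4$ on the part of $X_0$ beyond $N$. This gives a subanalytic family of compact manifolds $X_\tau$, each diffeomorphic to $X$. Let $X_t$ be its member over $M$ with parameter $t$.

By Robson's embedding theorem and the triangulation theorem, $X_t$ is homeomorphic to a polyhedron by a map definable over $\R\cup\{t\}$. The same formula works for all small real $\tau>0$. So $X_t$ is definably homeomorphic to $X(M)$, and in particular it is definably compact. It remains to give it a $K$-atlas.

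The sets $X^+=\{H_1(q)=1\}$ and $X^-=\{H_1(q)=0\}$ form an open partition of $X_t$. They are open in $X_0(M)$ and in $F^{-1}(t)$ respectively. We call a map on an open subset of $X_t$ \emph{holomorphic} if it is $K$-differentiable on both pieces.

\emph{Charts on the collar.} Choose finitely many subanalytic open sets $V_i\Subset U_i\Subset U_i'\Subset N$ such that the $V_i$ cover $\{|q|\leq3\}$. Choose them so that, after shrinking $\tau_0$, there are subanalytic holomorphic charts $(z_i,F)$ of $Z$ on $U_i'\times\{|\tau|<\tau_0\}$, with $z_i$ taking values in $\frac12\Delta$. Write $z_i^\tau=z_i(\cdot,\tau)$.

Choose subanalytic $C^2$ functions $\rho_i\geq0$ on $\C^n$, compactly supported in $z_i^0(U_i)$ and positive on $z_i^0(\overline V_i)$. Choose such a function $\rho_0\geq0$ on $N$ vanishing exactly on $\{|q|\leq1\}$. Let $R$ be a subanalytic $C^2$ retraction onto $N$ of a neighbourhood of $N$ in $\C^d$. For a family $h=(h_i)$ of maps close to $z_i^0$ on $U_i$, define
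\[
G[h](p)=R\left(\frac{\rho_0(p)\,p+\sum_i\rho_i(h_i(p))\,(z_i^0)^{-1}(h_i(p))}{\rho_0(p)+\sum_i\rho_i(h_i(p))}\right).
\]
The sums run over the $i$ with $p\in U_i$, and the $i$-th terms vanish near $\partial U_i$.

The map $G[h]$ is the identity outside $\bigcup U_i$, and we extend it by the identity beyond $N$. It is the identity everywhere when $h_i=z_i^0$. So if $h$ is sufficiently $C^1$-close to $(z_i^0)$, then $G=G[h]$ is a diffeomorphism satisfying
\begin{equation}\label{close}
G^{-1}(\overline V_i)\subset U_i,\qquad|q\circ G-q|<1/2.
\end{equation}

Let $\cR$ be a base defining everything introduced so far, together with a finite holomorphic atlas of $X_0\cap\{q>1\}$. Let $A$ be given by Theorem \ref{gluing}. Choose pairwise disjoint small cubes $c_{ij}+\delta\Delta\subset\Delta$, for $1\leq j\leq n$, and put
\begin{equation}\label{Ai}
A_i(z)=z+\varepsilon\big(A(c_{i1}+\delta z),\dots,A(c_{in}+\delta z)\big).
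\end{equation}
Fix a real $\varepsilon>0$ so small that each $A_i$ is biholomorphic on a neighbourhood of $\Delta$, and that $G^\tau=G[(A_i\circ z_i^\tau)_i]$ is a diffeomorphism satisfying \eqref{close} for all small $\tau$.

Given a perturbation $A^*$, define $A_i^*$ by \eqref{Ai} with $A^*$ in place of $A$. Put $\tau_l(p)=t\,(1-H_l(q(p)))$ and
\[
h_i^1(p)=A_i\big(z_i(p,\tau_1(p))\big),\qquad h_i^2(p)=A_i^*\big(z_i(p,\tau_2(p))\big),\qquad G_l=G[h^l].
\]
For $l=1,2$ the maps $h_i^l$ and $G_l$ are definable in $\cN_l$.

The map $h_i^1$ is holomorphic and is a local homeomorphism. It is injective on $U_i(M)$, because two points with the same image have the same standard part in $N$, and hence the same value of $\tau_1$.

The map $G_1$ equals $G^0$ on $X^+$ and $G^t$ on $X^-$. The homeomorphism $(G^0)^{-1}\circ G^t$ changes $q$ only by elements of $\mm_1$, so it preserves $X^+$ and $X^-$. Therefore $G_1$ is a homeomorphism of $X_t$.

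\emph{The perturbation.} Let $D$ be the set where $\tau_1\neq\tau_2$. On $D$ we have $\tau_1=t$ and $\tau_2=0$. It is the union of the monads, taken in $N(M)$, of the points $x\in N(k)$ with $0<q(x)\in\mm_1$. For each such $x$ choose an index $m=m(x)$ with $x\in V_m(k)$. On the monad of $x$ put $\psi=(z_m^t)^{-1}\circ z_m^0$, which is a permutation of that monad. Extend $\psi$ by the identity outside $D$.

If moreover $x\in\overline U_i(k)$, then on its monad we have $z_i^t\circ\psi=\gamma(z_i^0,t)$, where
\[
\gamma(\cdot,\tau)=\big(z_i^\tau\circ(z_m^\tau)^{-1}\big)\circ\big(z_m^0\circ(z_i^0)^{-1}\big).
\]
The map $\gamma$ is holomorphic in all its variables, and $\gamma(\cdot,0)$ is the identity. We define $A^*$ on the monads of the points $c_{ij}+\delta z_i^0(x)$ by requiring
\[
A_i^*(z)=A_i(\gamma(z,t))\qquad\text{on the monad of }z_i^0(x).
\]
Distinct triples $(i,j,x)$ give distinct monads, so these requirements do not conflict. Elsewhere put $A^*=A$. Solving \eqref{Ai} for $A^*$ and expanding in $(z,\tau)$ shows that $A^*$ is a perturbation of $A$. Let $\cM$ be the o-minimal structure given by Theorem \ref{gluing}.

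By construction $h_i^2=h_i^1\circ\psi$ on $U_i(M)$. Since $\rho_0$ vanishes on $D$, it follows that $G_2=G_1\circ\psi$.

\emph{The atlas.} On $V_i(M)$ we take the chart
\[
h_i^1\circ G_1^{-1}=h_i^2\circ G_2^{-1}.
\]
Next let $\zeta$ range over finite holomorphic atlases, definable in $(M,\cR)$, of $X_0(M)\cap\{q>1\}$ and of $F^{-1}(t)\cap\{q<-1\}$. The second atlas exists by Fact \ref{cover} below, applied to the coordinate projections $K^d\to K^n$ on the open subsets of the fibre where they are local isomorphisms. As $\psi$ is the identity on the domain of $\zeta$, we get charts
\[
\zeta\circ G_1^{-1}=\zeta\circ G_2^{-1}.
\]
All these charts are definable in both $\cN_1$ and $\cN_2$, hence in $\cM$. By \eqref{close} they cover $X_t$. Each becomes a holomorphic chart when composed with $G_1$, so the transition maps are $K$-differentiable. This makes $X_t$ a $K$-manifold in $\cM$.
\end{proof}

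The following standard fact was used in the last step. We include the short argument.

\begin{fact}\label{cover}
In an o-minimal structure on $M$, a definable local homeomorphism $f$ from a subset $U$ of $M^d$ to $M^e$ is injective on each member of some finite definable open cover of $U$.
\end{fact}

\begin{proof}
The fibres of $f$ are finite. By the trivialization theorem, $U$ is a finite union of definable sets $S$, each mapped homeomorphically onto its image. For $x\in S$ choose definably $\varepsilon(x)>0$ such that $f$ is injective on $U\cap B(x,2\varepsilon(x))$. Then choose definably $\delta(x)>0$ such that $x'\in S$ and $|f(x')-f(x)|<2\delta(x)$ imply $|x'-x|<\varepsilon(x)$.

Let $U_S$ be the union, over $x\in S$, of the sets $B(x,\varepsilon(x))\cap f^{-1}B(f(x),\delta(x))$. Suppose that $y,y'\in U_S$ come from $x,x'$ and that $f(y)=f(y')$. Then $|x-x'|<\max(\varepsilon(x),\varepsilon(x'))$. If the maximum is $\varepsilon(x)$, say, then $y$ and $y'$ both lie in $B(x,2\varepsilon(x))$, so $y=y'$.
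\end{proof}

We end with a word on dimension $4$. Taking products in Theorem \ref{abelian} shows that $S^3\times\Tt^{n-3}$ answers question (1) negatively for every $n\geq3$. The four dimensional case of the theorem of \cite{BaBe} is not treated here, but this example shows that it cannot follow merely from the existence of a commuting frame. We do not know which closed manifolds of dimension $\geq4$ carry a commuting frame, or a metric of constant curvature, in some o-minimal structure.

\begin{thebibliography}{99}
\footnotesize

\bibitem{BaBe} E. Baro and A. Berarducci, \emph{Topology of definable abelian groups in o-minimal structures}, Bull. London Math. Soc. 44 (2012).

\bibitem{BaOt} E. Baro and M. Otero, \emph{On o-minimal homotopy groups}, Q. J. Math. 61 (2010).

\bibitem{BeOt} A. Berarducci and M. Otero, \emph{Transfer methods for o-minimal topology}, J. Symbolic Logic 68 (2003).

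\bibitem{BMN} S. Brendle, F. C. Marques and A. Neves, \emph{Deformations of the hemisphere that increase scalar curvature}, Invent. Math. 185 (2011).

\bibitem{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem{ClLiRo} R. Cluckers, L. Lipshitz and Z. Robinson, \emph{Real closed fields with nonstandard and standard analytic structure}, J. London Math. Soc. 78 (2008).

\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge Univ. Press, 1998.

\bibitem{DrLe} L. van den Dries and A. H. Lewenberg, \emph{$T$-convexity and tame extensions}, J. Symbolic Logic 60 (1995).

\bibitem{DMM} L. van den Dries, A. Macintyre and D. Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. 140 (1994).

\bibitem{FiSt} R. Fintushel and R. J. Stern, \emph{Rational blowdowns of smooth $4$-manifolds}, J. Differential Geom. 46 (1997).

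\bibitem{FoKa} A. Fornasiero and E. Kaplan, \emph{Generic derivations on o-minimal structures}, J. Math. Log. 21 (2021).

\bibitem{Go} R. E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).

\bibitem{HLM85} H. M. Hilden, M. T. Lozano and J. M. Montesinos, \emph{On knots that are universal}, Topology 24 (1985).

\bibitem{HLM95} H. M. Hilden, M. T. Lozano and J. M. Montesinos, \emph{On a remarkable polyhedron geometrizing the figure eight knot cone manifolds}, J. Math. Sci. Univ. Tokyo 2 (1995).

\bibitem{HrPe} E. Hrushovski and Y. Peterzil, \emph{A question of van den Dries and a theorem of Lipshitz and Robinson; not everything is standard}, J. Symbolic Logic 72 (2007).

\bibitem{Ka} S. J. Kaplan, \emph{Constructing framed $4$-manifolds with given almost framed boundaries}, Trans. Amer. Math. Soc. 254 (1979).

\bibitem{LePa} Y. Lee and J. Park, \emph{A construction of Horikawa surface via $\Q$-Gorenstein smoothings}, Math. Z. 267 (2011).

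\bibitem{LG} O. Le Gal, \emph{A generic condition implying o-minimality for restricted $C^\infty$-functions}, Ann. Fac. Sci. Toulouse Math. 19 (2010).

\bibitem{Li} W. B. R. Lickorish, \emph{A representation of orientable combinatorial $3$-manifolds}, Ann. of Math. 76 (1962).

\bibitem{PeSt} Y. Peterzil and S. Starchenko, \emph{Complex analytic geometry in a nonstandard setting}, in: Model theory with applications to algebra and analysis, Vol. 1, Cambridge Univ. Press, 2008.

\bibitem{SWW} Y. Shi, W. Wang and G. Wei, \emph{Total mean curvature of the boundary and nonnegative scalar curvature fill-ins}, J. Reine Angew. Math. 784 (2022).

\bibitem{Sh} M. Shiota, \emph{O-minimal Hauptvermutung for polyhedra I}, Invent. Math. 196 (2014); see also arXiv:1002.1508, Theorem 2.1.

\bibitem{Wi} A. J. Wilkie, \emph{Some local definability theory for holomorphic functions}, in: Model theory with applications to algebra and analysis, Vol. 1, Cambridge Univ. Press, 2008.

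\end{thebibliography}

\end{document}
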